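\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The time of quantum search on the two dimensional lattice and on arbitrary graphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantum search by local steps is considered, with arbitrary memory and arbitrary
dependence on time. A square lattice with $N$ sites is shown to require order
$\sqrt{N\ln N}$ steps, which answers a question of Aaronson and Ambainis. On the torus
the best probability of success after $\tau\sqrt{N\ln N}$ steps tends to
$\sin^2\min(\sqrt{2\pi}\,\tau,\pi/2)$. Both the obstruction and the optimal algorithm come
from the logarithmic singularity of the lattice Green's function. The method also gives
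the search time on every graph, and it shows that deciding whether every row of the square
contains a mark takes $N^{5/8+o(1)}$ steps, and not $N^{3/4}$ as was conjectured.
\end{abstract}

\textbf{I. Introduction. \ }Quantum search in a space where signals travel with a finite
speed has been studied for more than twenty years (see \cite{Ben}, \cite{AA}, \cite{AKR},
\cite{CG}, \cite{Tu}). We work in the model of Aaronson and Ambainis \cite{AA}. Let
$\Gamma=(V,E)$ be a connected graph with $N\geq2$ vertices, and let $X\subset V$ be an
unknown set of marked vertices. A robot has a memory $\mathbb{C}^m$, where $m$ is
arbitrary. Its state is a unit vector $\psi\in l^2(V)\otimes\mathbb{C}^m$, which we
regard as a function $\psi(x)\in\mathbb{C}^m$. An algorithm with $T$ steps is an evolution
\begin{equation}
\psi_t^X=U_tO_t^X\psi_{t-1}^X,\qquad 1\leq t\leq T,\qquad \psi_0^X=\psi_0,  \label{ev}
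\end{equation}
followed by an orthogonal measurement. The operator $O_t^X$ multiplies $\psi(x)$ by one of
two unitary matrices, prescribed for each $t$ and $x$, according to whether $x\in X$ or
not. The vector $\psi_0$, the measurement and the unitary operators $U_t$ do not depend on
$X$. Each $U_t$ is local in one of the three senses introduced in \cite{AA}. Call an
operator $A$ a nearest neighbor operator if its blocks $A_{xy}$ vanish unless $x=y$ or
$x\sim y$. Then $U$ is

\emph{Z-local} if it is a nearest neighbor operator;

\emph{H-local} if $U=e^{iH}$, where $H=H^*$ is a nearest neighbor operator and
$\|H\|\leq\pi$;

\emph{C-local} if the standard basis can be split into groups, each supported at one
vertex or at two adjacent vertices, so that $U$ preserves the span of every group.

\noindent A C-local operator is both Z-local and H-local. Our algorithms are C-local,
start at a prescribed vertex $s$, and measure only the memory. Our lower bounds allow any
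measurement. In \cite{AA} the operator $O_t^X$ is the standard query. Any of our $O_t^X$
can be built from two such queries and an operation on the memory, so the two conventions
agree up to a constant factor. To \emph{decide} a question about $X$ means to answer it
with error probability at most $1/3$. We want to find the smallest $T$ which makes this
possible.

The answer is well known when locality is not required. Deciding whether $X=\emptyset$
takes order $\sqrt N$ steps \cite{Gr}, \cite{BBBV}, and Zalka \cite{Za} showed that
Grover's algorithm is optimal even in the constant. The order $\sqrt N$ is also attained on
cubic lattices of dimension $d\geq3$ \cite{AA}. In dimension two, every known algorithm
loses a logarithm. For one marked vertex the bound $O(\sqrt N\ln^{3/2}N)$ of \cite{AA} was
improved to $O(\sqrt N\ln N)$ by Ambainis, Kempe and Rivosh \cite{AKR} (see also
\cite{CG}), and to $O(\sqrt{N\ln N})$ by Tulsi \cite{Tu} and, in another way, in
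\cite{ABNOR}. Aaronson and Ambainis asked for the true complexity on the square, and in
particular whether the logarithm can be removed. Lower bounds exist for restricted classes
of quantum walks \cite{MNRS}, but for general algorithms we know of no earlier bound beyond
order $\sqrt N$.

We show that the logarithm cannot be removed. On the square and on the torus with $N$
sites, in each of the three models, deciding between no marks and at least $k$ marks takes
\begin{equation}
T\asymp\sqrt{N\ln(N/k)},\qquad 1\leq k\leq N/64,  \label{i1}
\end{equation}
steps (Theorem \ref{tgrid}). For C-local search on the torus we also obtain the analogue
of Zalka's result (Theorem \ref{tsharp}). The best probability of finding a single marked
vertex in $\tau\sqrt{N\ln N}$ steps tends to
\begin{equation}
\sin^2\min\left(\sqrt{2\pi}\,\tau,\ \pi/2\right).  \label{i2}
\end{equation}
Thus $(1+o(1))\sqrt{\pi N\ln N/8}$ steps are necessary and sufficient for success with
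probability tending to one.

Formula (\ref{i1}) is a case of a general result (Theorem \ref{tgen}). On every graph the
C-local search time is, within absolute constants, the square root of the worst commute
time between $s$ and another vertex, minimized over reversible random walks. In other
words, the electric network algorithm of Belovs \cite{Be} with the best conductances is
optimal among all algorithms. The same holds in the other two models if the degrees are
bounded, and up to a factor $O(\sqrt{\ln N})$ on all graphs.

Another problem posed in \cite{AA} is to decide whether every row of the square contains a
mark. The bounds given there are of orders $\sqrt N$ and $N^{3/4}$, and the second was
conjectured to be optimal. We prove that the complexity lies between $cN^{5/8}$ and
$CN^{5/8}\ln^{3/2}N$ (Theorem \ref{trow}). The remaining logarithmic factor is not
determined here.

Our analysis of the torus parallels the work of Islami and Vainberg \cite{IV} on the lattice wave
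equation with a local perturbation. They reduce the perturbed problem to a finite linear
system formed from the free Green's function, and read off the large time behavior from the
logarithmic singularities of that function. They treat the bottom of the spectrum by
applying Green's formula to a solution built from the logarithmic kernel. A marked vertex
is also a local perturbation. For a suitable quantum walk the finite system is one
equation, and its root gives the frequency in (\ref{i2}). For an arbitrary algorithm we
apply a Green's formula to the perturbed and the unperturbed evolutions, with a weight that
vanishes at the perturbation:
\begin{equation*}
\left\langle\psi_t^\emptyset,\ \left(1-G_0(\cdot-w)/G_0(0)\right)\psi_t^{\{w\}}\right\rangle .
\end{equation*}
Here $G_0$ is the Green's function of the torus. The queries do not change this quantity,
and the motion changes it at a rate controlled by the Dirichlet sum of the weight. That sum
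is $1/G_0(0)\sim4\pi/\ln N$. Following the inner products of states for different inputs
is the adversary method of Ambainis \cite{Am}. The new ingredient is the spatial weight.
(A logarithmic lower bound for a different problem, search with variable query times,
is in \cite{AKV}.)

Section II contains the properties of the Green's function. Arbitrary graphs are treated in
Section III, formulas (\ref{i1}) and (\ref{i2}) are proved in Section IV, and Section V is
about the rows. The letters $c,C$ in estimates denote positive absolute constants.

\bigskip
\textbf{II. Unperturbed problem. \ }Let $\mathbb{Z}_L^2$ be the discrete torus, with
$L\geq8$ and $N=L^2$. Let $|x|$ be the distance from $x$ to $0$ in the maximum norm. For an
edge $e=\{x,y\}$ of any graph we write $|\nabla_ef|=|f(x)-f(y)|$. The operator
$-\Delta u(x)=4u(x)-\sum_{y\sim x}u(y)$ has the eigenvalues
\begin{equation*}
\varphi(\sigma)=4-2\cos\sigma_1-2\cos\sigma_2,\qquad
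\sigma=2\pi j/L,\quad j\in\mathbb{Z}^2\cap(-L/2,L/2]^2 .
\end{equation*}
We have $\varphi(\sigma)\geq4\|\sigma\|^2/\pi^2$, where $\|\sigma\|$ is the Euclidean norm.
In particular, $\varphi(\sigma)\geq16/N$ for $\sigma\neq0$. The kernel of
$(-\Delta-\lambda)^{-1}$ is $G_\lambda(x-y)-1/(N\lambda)$, where
\begin{equation}
G_\lambda(x)=\frac1N\sum_{\sigma\neq0}\frac{e^{i\sigma x}}{\varphi(\sigma)-\lambda},
\qquad(-\Delta-\lambda)G_\lambda=\delta_0-\frac1N.  \label{G}
\end{equation}
The function $G_\lambda$ is real and has mean zero. Put $\gamma=G_0(0)$. The first
statement below is the finite volume form of the logarithmic branch point at the bottom of
the spectrum studied in \cite{IV}. All four statements are elementary.

\begin{theorem}
\label{tG} Let $0\leq\lambda\leq8/N$.

1) $\gamma=\frac{1}{4\pi}\ln N+O(1)$, \ $G_\lambda(0)=\gamma+O(1)$, \ and
$\|G_\lambda\|^2\leq CN$.

2) For every edge $e$, \ $\sum_w|\nabla_eG_0(\cdot-w)|^2=\gamma/2$.

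3) If $1\leq r\leq L$, the sum of $|\nabla_eG_\lambda|^2$ over the edges with both ends in
$\{|x|\geq r\}$ is at most $CN/r^2$.

4) If $1\leq k\leq N/64$ and $|M|\geq k$, then for every function $f$
\begin{equation*}
\Big|\frac1{|M|}\sum_{x\in M}f(x)-\frac1N\sum_xf(x)\Big|^2\leq C\ln(N/k)\sum_e|\nabla_ef|^2 .
\end{equation*}
\end{theorem}

\textbf{Proof.} The difference $1/\varphi(\sigma)-1/\|\sigma\|^2$ is bounded. Hence
\begin{equation*}
\gamma=\frac1{4\pi^2}\sum_{j\neq0}\frac1{\|j\|^2}+O(1)=\frac{\ln L}{2\pi}+O(1).
\end{equation*}
Next, $\varphi-\lambda\geq\varphi/2$ for $\sigma\neq0$, and
$N^{-1}\sum_{\sigma\neq0}\varphi^{-2}\leq CN\sum_{j\neq0}\|j\|^{-4}\leq CN$. This gives
$\|G_\lambda\|^2\leq CN$ by Parseval's identity, and also
$0\leq G_\lambda(0)-\gamma\leq CN\lambda\leq C$.

By (\ref{G}), $\sum_e|\nabla_eG_0|^2=\langle G_0,-\Delta G_0\rangle=\gamma$. The
horizontal and the vertical edges contribute equally, which proves 2).

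For real functions $v,\eta$, summation by parts gives
\begin{equation*}
\sum_e|\nabla_e(\eta v)|^2=\sum_x\eta^2v\,(-\Delta v)+\sum_{e=\{x,y\}}v(x)v(y)|\nabla_e\eta|^2 .
\end{equation*}
Take $v=G_\lambda$ and $\eta=\min(1,|x|/r)$. Since $\eta(0)=0$, the first sum on the right
is at most $\lambda\|v\|^2+N^{-1/2}\|v\|\leq C$. The second is at most
$2r^{-2}\|v\|^2$. This proves 3).

Let $\nu(\sigma)=|M|^{-1}\sum_{x\in M}e^{i\sigma x}$. By the Cauchy--Schwarz inequality for
Fourier coefficients, 4) holds with the factor
$N^{-1}\sum_{\sigma\neq0}|\nu|^2/\varphi$ in front of the Dirichlet sum. Since
$|\nu|\leq1$, the terms with $\|\sigma\|\leq k^{-1/2}$ contribute at most $C\ln(N/k)$.
Since $N^{-1}\sum|\nu|^2=1/|M|$, the others contribute at most $Ck/|M|\leq C$. This proves
Theorem \ref{tG}.

\bigskip
\textbf{III. The perturbed evolution on an arbitrary graph. \ }Fix the starting vertex $s$
and a nonempty family $\mathcal{M}$ of nonempty subsets of $V\setminus\{s\}$. Let $Q$ be
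the least number of steps in which a robot starting at $s$ can decide between
$X=\emptyset$ and $X\in\mathcal{M}$. For conductances $c_e\geq0$ with $\sum_ec_e=1$, put
\begin{equation*}
\capa_c(M)=\min\Big\{\sum_ec_e|\nabla_ef|^2:\ f(s)=0,\ f=1\text{ on }M\Big\},
\end{equation*}
and define $\R$ by
\begin{equation}
\frac1\R=\max_c\ \min_{M\in\mathcal{M}}\ \capa_c(M).  \label{R}
\end{equation}
Then $1\leq\R<\infty$. If all $c_e$ are positive, $2/\capa_c(\{w\})$ is the commute time
between $s$ and $w$ for the random walk with these conductances \cite{CRRST}. This gives
the interpretation of $\R$ mentioned in the introduction.

Let $D$ be the maximal degree of $\Gamma$, and let $\kappa_0=\min(D,8\ln N)^{1/2}$. We set
$\kappa=1$ in the C-local model, $\kappa=\kappa_0$ in the Z-local model, and
$\kappa=\pi\kappa_0$ in the H-local model.

\begin{theorem}
\label{tgen} For every connected graph, every $s$ and every $\mathcal{M}$,
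\begin{equation*}
\frac{\sqrt\R}{35\,\kappa}\leq Q\leq13\sqrt\R .
\end{equation*}
\end{theorem}

The upper bound is essentially that of \cite{Be}. We shall include its proof in order to
check locality. The lower bound needs three lemmas. A real function $f$ on $V$ is
identified with the operator of multiplication by $f$, and we write
\begin{equation*}
\phi_t^X=O_t^X\psi_{t-1}^X,\qquad A_t(f)=U_t^*fU_t-f=U_t^*[f,U_t].
\end{equation*}
The operator $A_t(f)$ is self-adjoint. The first lemma is the Green's formula for
(\ref{ev}).

\begin{lemma}
\label{lgreen} Let $f=1$ on the symmetric difference of $X$ and $Y$, and let
$J_t=\langle\psi_t^X,(1-f)\psi_t^Y\rangle$. Then
\begin{equation*}
J_{t-1}=\langle\phi_t^X,(1-f)\phi_t^Y\rangle,\qquad
J_t-J_{t-1}=-\langle A_t(f)\phi_t^X,\phi_t^Y\rangle .
\end{equation*}
\end{lemma}

\textbf{Proof.} At each vertex either $1-f=0$, or $O_t^X$ and $O_t^Y$ act by the same
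unitary matrix. Hence $(O_t^X)^*(1-f)O_t^Y=1-f$, which is the first formula. The second
follows from it and from $\psi_t=U_t\phi_t$.

\begin{lemma}
\label{lcomm} Let $f_i$ be finitely many real functions and let $\E$ denote the average
over $i$ with respect to a probability distribution $\mu_i$. Suppose that
$\E|\nabla_ef_i|^2\leq\varepsilon^2$ for every edge $e$. Then, for every local $U$ and
every unit vector $\phi$,
\begin{equation*}
\E\,\|[f_i,U]\phi\|^2\leq\kappa^2\varepsilon^2 .
\end{equation*}
\end{lemma}

\textbf{Proof.} Let $U$ be C-local. The span of each group of basis vectors is invariant
under $U$ and under all $f_i$. On a group supported at $x\sim y$ we have
$[f_i,U]=(f_i(x)-f_i(y))[\Pi,U]$, where $\Pi$ is the projection onto the vertex $x$. The
norm of $[\Pi,U]$ equals that of $U^*\Pi U-\Pi$, a difference of two orthogonal
projections, so it is at most $1$. Summing over the groups gives the claim with $\kappa=1$.

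For the other two models, let $A$ be any nearest neighbor operator. We claim that
\begin{equation}
\E\,\|[f_i,A]\phi\|^2\leq\kappa_0^2\,\varepsilon^2\|A\|^2.  \label{nn}
\end{equation}
The blocks of $[f_i,A]$ are $(f_i(x)-f_i(y))A_{xy}$. By the Cauchy--Schwarz inequality the
left side of (\ref{nn}) is at most
$D\varepsilon^2\sum_y\sum_x\|A_{xy}\phi(y)\|^2\leq D\varepsilon^2\|A\|^2$.

To replace $D$ by $8\ln N$, let $F=\sum_i\zeta_i\sqrt{\mu_i}f_i$, where the $\zeta_i$ are
independent standard Gaussian variables, and let $\ell=\max_e|\nabla_eF|$. The left side of
(\ref{nn}) is the expectation of $\|[F,A]\phi\|^2$. For unit vectors $a,b$, the function
$\langle a,e^{i\tau F}Ae^{-i\tau F}b\rangle$ of $\tau\in\mathbb{R}$ is an exponential sum
with frequencies in $[-\ell,\ell]$, bounded by $\|A\|$. Bernstein's inequality bounds its
derivative by $\ell\|A\|$. Thus $\|[F,A]\|\leq\ell\|A\|$. The expectation of
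$\exp(|\nabla_eF|^2/4\varepsilon^2)$ is at most $\sqrt2$ for each $e$. By Jensen's
inequality the expectation of $\ell^2$ is at most
$4\varepsilon^2\ln(\sqrt2|E|)\leq8\varepsilon^2\ln N$. This proves (\ref{nn}).

In the Z-local case take $A=U$. In the H-local case take $A=H$ and apply Minkowski's
inequality to
\begin{equation}
[f,e^{iH}]=i\int_0^1e^{i(1-\tau)H}[f,H]e^{i\tau H}d\tau .  \label{duh}
\end{equation}
This proves Lemma \ref{lcomm}.

\begin{lemma}
\label{ldual} There are finitely many sets $M_i\in\mathcal{M}$ (possibly repeated),
functions $f_i$ with $f_i(s)=0$ and $f_i=1$ on $M_i$, and a probability distribution on the
indices $i$, such that $\E|\nabla_ef_i|^2\leq1/\R$ for every edge $e$.
\end{lemma}

\textbf{Proof.} Let $\mathcal{K}\subset\mathbb{R}^E$ be the convex hull of the vectors
$(|\nabla_ef|^2)_{e\in E}$, where $f:V\to[0,1]$ vanishes at $s$ and equals $1$ on some
$M\in\mathcal{M}$. This set is compact. Truncating $f$ to $[0,1]$ does not increase any
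$|\nabla_ef|$. Hence (\ref{R}) and the minimax theorem give
\begin{equation*}
\frac1\R=\max_c\min_{q\in\mathcal{K}}\sum_ec_eq_e=\min_{q\in\mathcal{K}}\max_eq_e .
\end{equation*}
A minimizing $q$ is a finite convex combination of the required form.

\medskip
\textbf{Proof of Theorem \ref{tgen}.} We start with the lower bound. If a measurement
accepts one unit vector with probability $a\leq1/3$ and another with probability
$b\geq2/3$, then the modulus of their inner product is at most
\begin{equation}
\sqrt{ab}+\sqrt{(1-a)(1-b)}\leq2\sqrt2/3.  \label{fid}
\end{equation}
Take $M_i,f_i$ from Lemma \ref{ldual}, let $\varepsilon=\R^{-1/2}$, and put
\begin{equation*}
p_t=\mathrm{Re}\,\E\langle\psi_t^\emptyset,(1-f_i)\psi_t^{M_i}\rangle,\qquad
m_t=\big(\E\|f_i\psi_t^\emptyset\|^2\big)^{1/2}.
\end{equation*}
Since $f_i(s)=0$, we have $p_0=1$ and $m_0=0$. Lemmas \ref{lgreen} and \ref{lcomm} give
$p_t\geq p_{t-1}-\kappa\varepsilon$. The $f_i$ commute with $O_t^\emptyset$, so Lemma
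\ref{lcomm} also gives $m_t\leq m_{t-1}+\kappa\varepsilon$. For a correct algorithm,
(\ref{fid}) now implies
\begin{equation*}
1-T\kappa\varepsilon\leq p_T\leq2\sqrt2/3+m_T\leq2\sqrt2/3+T\kappa\varepsilon .
\end{equation*}
Hence $T\kappa\varepsilon\geq(1-2\sqrt2/3)/2>1/35$.

For the upper bound, let $c$ attain the maximum in (\ref{R}), and let
$\beta=\sqrt{18\R}$. We use basis vectors $|x,y\rangle$, $x\sim y$, in which the robot is
at $x$ and remembers $y$, and one more vector $|*\rangle$ located at $s$. All operators act
as the identity on unused basis vectors. Put
\begin{equation*}
v_x=\sum_{y\sim x}\sqrt{c_{xy}}\,|x,y\rangle+\delta_{x,s}\,\beta^{-1}|*\rangle,
\end{equation*}
and let $\Pi_x$ be the projection onto the span of $v_x$. Let $O^X$ act at $x$ as
$2\Pi_x-1$ if $x\notin X$, and as $-1$ if $x\in X$. The operator
$S|x,y\rangle=|y,x\rangle$, $S|*\rangle=-|*\rangle$ is C-local, so $W=SO^X$ is one step.

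Prepare a counter in the uniform superposition of $0,\dots,K-1$. Apply $W^t$ to
$|*\rangle$ when the counter equals $t$, and accept if the counter is then found in its
original state. This takes $K-1$ steps, and the probability of acceptance is $\|z\|^2$,
where $z=K^{-1}\sum_{t<K}W^t|*\rangle$.

If $X=\emptyset$, the vector $v=\sum_xv_x$ satisfies $(1-W)v=2\beta^{-1}|*\rangle$. The sum
defining $z$ telescopes, and
\begin{equation*}
\|z\|\leq\beta\|v\|/K=\sqrt{36\R+1}/K.
\end{equation*}
If $X\in\mathcal{M}$, let $f$ be a minimizer for $\capa_c(X)$, and put
\begin{equation*}
h=\frac1{\capa_c(X)}\sum_x\sum_{y\sim x}\sqrt{c_{xy}}\,(f(y)-f(x))|x,y\rangle-\beta|*\rangle .
\end{equation*}
The sum $\sum_yc_{xy}(f(y)-f(x))$ vanishes for $x\notin X\cup\{s\}$ by minimality.
Summation by parts shows that it equals $\capa_c(X)$ for $x=s$. Hence $h\perp v_x$ for all
$x\notin X$, so $O^Xh=-h$. Also $Sh=-h$, and therefore $Wh=h$. Since
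$\|h\|^2=2/\capa_c(X)+\beta^2\leq20\R$, we obtain
\begin{equation*}
\|z\|^2\geq|\langle h,z\rangle|^2/\|h\|^2=\beta^2/\|h\|^2\geq9/10.
\end{equation*}
The choice $K=\lceil2\sqrt{36\R+1}\,\rceil$ gives error at most $1/4$ and
$K-1\leq13\sqrt\R$. This proves Theorem \ref{tgen}.

\bigskip
\textbf{IV. The large time behavior on the lattice. \ }The square with $N=L^2$ sites is the
graph obtained from $\mathbb{Z}_L^2$ by deleting the edges that wrap around. We first
determine the order of the search time, and then the constant.

\begin{theorem}
\label{tgrid} Let $1\leq k\leq N/64$. On the square and on the torus, for any starting
vertex and in each of the three models, the least number of steps needed to decide between
$X=\emptyset$ and $|X|\geq k$ lies between $c\sqrt{N\ln(N/k)}$ and $C\sqrt{N\ln(N/k)}$. The
lower bound also holds under the promise that $|X|$ equals $0$ or $k$.
\end{theorem}

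\textbf{Proof.} The vertex $s$ can be inspected in one step, so we may assume that it is
not marked. Let $\mathcal{M}$ consist of the subsets of $V\setminus\{s\}$ with at least $k$
elements. Capacity is monotone, so $\R$ is the same if only the sets with exactly $k$
elements are kept. Since $\kappa\leq2\pi$, it suffices by Theorem \ref{tgen} to show that
$\R\asymp N\ln(N/k)$. Consider first the torus.

Let $\Lambda=\ln(L/(4\sqrt k))$. Then $\Lambda\geq\frac16\ln(N/k)\geq\ln2$. Define
\begin{equation*}
f(x)=\min\big(1,\ \Lambda^{-1}\ln_+(L/(4|x|))\big),\qquad f(0)=1.
\end{equation*}
This function equals $1$ on $\{|x|\leq\sqrt k\}$, which has at least $k$ points, and it
vanishes on at least $N/2$ points. There are $O(j)$ edges between the layers $|x|=j$ and
$|x|=j+1$. On these edges $|\nabla_ef|\leq1/(j\Lambda)$, and $\nabla_ef=0$ unless
$\lfloor\sqrt k\rfloor\leq j\leq L/4$. Hence $\sum_e|\nabla_ef|^2\leq C/\Lambda$. For any
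conductances it follows that
\begin{equation*}
\sum_w\sum_ec_e|\nabla_ef(\cdot-w)|^2\leq C/\Lambda .
\end{equation*}
At least $N/2$ of the translates $f(\cdot-w)$ vanish at $s$. One of them shows that
$\capa_c(M)\leq C/(N\Lambda)$ for some $M\in\mathcal{M}$. Thus $\R\geq cN\ln(N/k)$.

For the opposite bound, join $s$ to every vertex by a shortest path, and let $n_e$ be the
fraction of these $N$ paths which contain $e$. Then $\sum_en_e\leq L$. As there are $2N$
edges, we can choose conductances with $c_e\geq1/(4N)+n_e/(2L)$. Let $f(s)=0$ and $f=1$ on
$M\in\mathcal{M}$. Write $\bar f$ for the mean of $f$, and
$\mathcal{E}=\sum_ec_e|\nabla_ef|^2$. Then
\begin{equation*}
|\bar f|^2\leq\Big(\sum_en_e|\nabla_ef|\Big)^2\leq2N\mathcal{E},\qquad
|1-\bar f|^2\leq CN\ln(N/k)\,\mathcal{E},
\end{equation*}
where the last inequality is part 4) of Theorem \ref{tG}. Hence
$\mathcal{E}\geq c/(N\ln(N/k))$, and $\R\leq CN\ln(N/k)$.

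The square is a subgraph of the torus, so its $\R$ is no smaller. Conversely, arrange the
numbers $0,\dots,L-1$ around a cycle in the order $0,2,4,\dots,5,3,1$. Doing this in both
coordinates gives a bijection from the torus to the square which sends the ends of each
edge $e$ to the ends of a path of length at most two. Add $c_e/2$ to the conductance of
each edge of that path. The total conductance is at most $1$, and by the Cauchy--Schwarz
inequality capacities decrease by a factor of at most $4$. The bijection preserves
cardinalities, so $\R$ for the square is at most four times $\R$ for the torus. This proves
Theorem \ref{tgrid}.

\medskip
Algorithms may be combined adaptively in the usual way. An intermediate measurement is
replaced by recording its outcome (or the position of the robot) in fresh memory. Steps
controlled by this record are still C-local, and shorter branches are padded with idle
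steps. In particular, we can pass from detecting a mark to finding one.

\begin{lemma}
\label{lfind} Let $r\geq2$ and $0<\eta\leq1/2$. A robot inside a square of side $r$ can
find a marked vertex of that square, or report that there is none, with error at most
$\eta$ in $Cr\sqrt{\ln r}\,\ln(1/\eta)$ steps.
\end{lemma}

\textbf{Proof.} At stage $j=0,1,\dots$ the robot has a square of side
$\lceil r2^{-j}\rceil$. It covers this square by four subsquares of side
$\lceil r2^{-j-1}\rceil$, tests each for marks, and continues with one that passes the
test. If none passes, it reports that there are no marks. A test is the majority of
$O(j+\ln(1/\eta))$ runs of the algorithm of Theorem \ref{tgrid} with $k=1$, and has error
at most $\eta2^{-j-3}$. Squares of side less than $8$ are inspected directly. The errors
add up to at most $\eta$. The number of steps, including the travel between runs, is at
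most $C\sum_jr2^{-j}\sqrt{\ln r}\,(j+\ln(1/\eta))$, which gives the claim.

\medskip
Now let $X=\{w\}$, where $w$ is uniformly distributed on the torus. Denote by $P_N(T)$ the
supremum, over C-local algorithms with $T$ steps, of the probability that the measurement
returns $w$.

\begin{theorem}
\label{tsharp} For every $\tau>0$,
\begin{equation*}
\lim_{L\to\infty}P_N\big(\lfloor\tau\sqrt{N\ln N}\rfloor\big)
=\sin^2\min\big(\sqrt{2\pi}\,\tau,\ \pi/2\big).
\end{equation*}
The upper bound holds for an arbitrary initial state $\psi_0$. The limit is attained,
uniformly in $w$, by algorithms which start at one vertex.
\end{theorem}

\textbf{Proof.} We begin with the upper bound, and we may assume that
$\sqrt{2\pi}\,\tau<\pi/2$. Let $\E$ be the average over $w$, and let
$f_w=G_0(\cdot-w)/\gamma$. Then $f_w(w)=1$, and Theorem \ref{tG} gives
\begin{equation}
\E f_w(x)=0,\qquad\E f_w(x)^2=\delta^2,\qquad
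\E|\nabla_ef_w|^2=\varepsilon^2=\frac1{2N\gamma}\sim\frac{2\pi}{N\ln N}  \label{fw}
\end{equation}
for all $x$ and $e$, where $\delta=O(1/\ln N)$. Put
\begin{equation*}
\rho=1+\delta,\qquad p_t=\mathrm{Re}\,\E\langle\psi_t^\emptyset,(1-f_w)\psi_t^{\{w\}}\rangle .
\end{equation*}
By (\ref{fw}), $p_0=1$.

We shall use the following observation twice. Let $\xi$ and $\xi^w$ be unit vectors, and
let $B=\mathrm{Re}\,\E\langle\xi,\xi^w\rangle$ and
$p=\mathrm{Re}\,\E\langle\xi,(1-f_w)\xi^w\rangle$. By (\ref{fw}), $|p-B|\leq\delta$. Since
$|B|\leq1$, this implies $|p|\leq\rho$ and
\begin{equation}
\E\|\xi^w-B\xi\|^2=1-B^2\leq\rho^2-p^2.  \label{obs}
\end{equation}

Apply it with $\xi=\phi_t^\emptyset$ and $\xi^w=\phi_t^{\{w\}}$. Then $p=p_{t-1}$ by Lemma
\ref{lgreen}. The first relation in (\ref{fw}) gives $\E A_t(f_w)=0$, so a multiple of
$\xi$ can be subtracted in the Green's formula:
\begin{equation*}
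p_t-p_{t-1}=-\mathrm{Re}\,\E\langle A_t(f_w)\xi,\ \xi^w-B\xi\rangle .
\end{equation*}
Lemma \ref{lcomm} and (\ref{obs}) yield
$|p_t-p_{t-1}|\leq\varepsilon(\rho^2-p_{t-1}^2)^{1/2}$. Write $p_t=\rho\cos\theta_t$ with
$0\leq\theta_t\leq\pi$. Then $\theta_0=\arccos(1/\rho)=o(1)$, and
\begin{equation*}
\cos\theta_t\geq\cos\theta_{t-1}-\varepsilon\sin\theta_{t-1}.
\end{equation*}
Let $\omega=2\arcsin(\varepsilon/2)$. If $\theta\geq0$ and $\theta+\omega\leq\pi/2$, then
\begin{equation*}
\cos\theta-\cos(\theta+\omega)=\varepsilon\sin(\theta+\omega/2)\geq\varepsilon\sin\theta .
\end{equation*}
For $T=\lfloor\tau\sqrt{N\ln N}\rfloor$ we have
$\theta_0+T\omega\to\sqrt{2\pi}\,\tau<\pi/2$. Hence, for large $L$, induction gives
$\theta_t\leq\theta_0+t\omega$ for all $t\leq T$.

Let $\Pi_w$ be the mutually orthogonal projections corresponding to the answers $w$. Apply
(\ref{obs}) with $\xi=\psi_T^\emptyset$ and $\xi^w=\psi_T^{\{w\}}$. Since
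$\E\|\Pi_w\xi\|^2\leq1/N$, the probability of success $P=\E\|\Pi_w\xi^w\|^2$ satisfies
\begin{equation}
\sqrt P\leq\big(\E\|\xi^w-B\xi\|^2\big)^{1/2}+N^{-1/2}
\leq\rho\sin(\theta_0+T\omega)+N^{-1/2}.  \label{up}
\end{equation}
This proves the upper bound.

To attain it we use the walk of \cite{AKR}, followed, as in \cite{ABNOR}, by a search near
the observed position. The memory holds a direction $d\in\{(\pm1,0),(0,\pm1)\}$. One step
is $W=SO$, where $(S\psi)(x,d)=\psi(x+d,-d)$ and
\begin{equation*}
(O\psi)(x,d)=\tfrac12\sum_{d'}\psi(x,d')-\psi(x,d)\quad(x\neq w),\qquad
(O\psi)(w,d)=-\psi(w,d).
\end{equation*}
The initial state is the constant $\psi_0=1/(2L)$. It can be prepared from one vertex in
$O(L)$ steps by rotations between adjacent sites, first along a row and then along all
columns.

As in \cite{Sz}, the slow motion of this walk is governed by the lowest eigenvalue of
$-\Delta$ with the Dirichlet condition at $w$. We find it from the free Green's function.
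By (\ref{G}), the function
\begin{equation*}
u=1-G_\lambda(\cdot-w)/G_\lambda(0)
\end{equation*}
vanishes at $w$, and it solves $-\Delta u=\lambda u$ elsewhere exactly when
\begin{equation}
N\lambda\,G_\lambda(0)=1.  \label{sec}
\end{equation}
This is the finite system of \cite{IV} for an infinite potential at one site. By part 1) of
Theorem \ref{tG}, for large $L$ equation (\ref{sec}) has a root $\lambda\in(0,8/N)$, and
$\lambda\sim1/(N\gamma)$. Define $\alpha\in(0,\pi/2)$ by $\cos\alpha=1-\lambda/4$. Then
\begin{equation}
\alpha^2\sim\frac1{2N\gamma}\sim\frac{2\pi}{N\ln N},\qquad\|u-1\|=O(L/\gamma).  \label{al}
\end{equation}
Note that $\alpha\sim\varepsilon$, where $\varepsilon$ is the rate in (\ref{fw}).

Let $a(x,d)=u(x)/(2\|u\|)$ and $b=Sa$, so that $b(x,d)=u(x+d)/(2\|u\|)$. These are unit
vectors, and $\|a-\psi_0\|=o(1)$ by (\ref{al}). We have $u(w)=0$ and
$\frac14\sum_du(x+d)=u(x)\cos\alpha$ for $x\neq w$. It follows that
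\begin{equation*}
\langle a,b\rangle=\cos\alpha,\qquad Oa=a,\qquad Ob=2a\cos\alpha-b .
\end{equation*}
Thus $Wa=b$ and $Wb=2b\cos\alpha-a$. Solving this recurrence, we obtain
\begin{equation}
W^ta=a\cos t\alpha+n\sin t\alpha,\qquad n=\frac{b-a\cos\alpha}{\sin\alpha},\quad\|n\|=1.
\label{rot}
\end{equation}

Let $r=\lceil L(\ln N)^{-1/4}\rceil$, and let $\Pi$ be the projection onto the sites with
$|x-w|\leq r$. Since $r=o(L)$ and $a$ is close to $\psi_0$, we have $\|\Pi a\|=o(1)$. Next,
$n=(b-a)/\sin\alpha+a\tan(\alpha/2)$, and part 3) of Theorem \ref{tG} gives
\begin{equation*}
\frac{\|(1-\Pi)(b-a)\|^2}{\sin^2\alpha}\leq
\frac{CN/r^2}{\|u\|^2\,G_\lambda(0)^2\sin^2\alpha}\leq\frac{CN}{r^2\gamma}=o(1).
\end{equation*}
Hence $\|(1-\Pi)n\|=o(1)$. Together with (\ref{rot}) this shows that
\begin{equation*}
\|\Pi W^t\psi_0\|^2=\sin^2t\alpha+o(1),
\end{equation*}
uniformly in $t$ and $w$.

After $t$ steps of the walk the robot records its position. It then applies Lemma
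\ref{lfind}, with $\eta=1/\ln N$, to the square of side $2r+1$ centered there. It finds $w$
with probability at least $\sin^2t\alpha-o(1)$. The preparation and the last stage together
take
\begin{equation*}
T'=O\big(L+r\sqrt{\ln N}\,\ln\ln N\big)=o(\sqrt{N\ln N})
\end{equation*}
steps. Take $t=\min(T-T',\lfloor\pi/(2\alpha)\rfloor)$. By (\ref{al}),
$t\alpha\to\min(\sqrt{2\pi}\,\tau,\pi/2)$. This proves Theorem \ref{tsharp}.

\medskip
\textbf{Remark.} The proof of (\ref{up}) applies to Z-local and H-local steps with
$\kappa\varepsilon$ in place of $\varepsilon$. It applies to the square because the square
is a subgraph of the torus. So in all these cases an algorithm with $o(\sqrt{N\ln N})$
steps finds a random marked vertex with probability $o(1)$, whatever its initial state.

\bigskip
\textbf{V. A mark in every row. \ }In this section $X$ is an arbitrary subset of the square
with $N=L^2$ sites, and $L$ is large.

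\begin{theorem}
\label{trow} In each of the three models, the least number of steps needed to decide
whether every row of the square contains a marked vertex lies between $cN^{5/8}$ and
$CN^{5/8}\ln^{3/2}N$.
\end{theorem}

\textbf{Proof.} For the upper bound let $b=\lceil\sqrt L\rceil$. Divide the rows into at
most $b$ strips, each of at most $b$ rows. Divide each strip into at most $b$ blocks, each
of at most $b$ columns.

To test one strip, the robot travels to it and keeps a list of its rows in which no mark
has yet been found. It visits the blocks from left to right. In the current block it uses
Lemma \ref{lfind}, with $\eta=L^{-3}$, to look for a mark in a listed row. (It searches a
square of side $b$ containing the block and ignores all other marks.) If a mark is found,
its row is deleted from the list and the search is repeated. Otherwise the robot moves to
the next block. The strip passes if the list is empty at the end. Each call deletes a row
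or finishes a block, so $2b$ calls suffice. The test therefore takes $O(L\ln^{3/2}L)$ steps
and has error at most $2bL^{-3}\leq L^{-2}$.

Run this test under the control of a register holding the number of the strip, change the
sign if the strip fails, and run the test backwards. Up to an error $2/L$ in norm, the
robot returns to $s$ with clean working memory, and the result is a phase query to the bit
``this strip has an empty row''. Grover's algorithm, in the form \cite{BBHT}, decides with
error at most $1/4$ whether one of $b$ bits equals $1$ using $O(\sqrt b)$ such queries. Its
other operations act on the memory only. The additional error is $O(\sqrt b/L)$, and the
total number of steps is $O(L^{5/4}\ln^{3/2}L)$.

For the lower bound we use Lemma \ref{lgreen} with inputs similar to those in the lower
bound for surjectivity \cite{BM}. Now let $b=\lfloor\sqrt{L/2}\rfloor$ and
$h=b\lfloor L/b\rfloor\geq L/2$. Divide the first $h$ rows into strips of $b$ rows. Divide
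the first $2b^2$ columns of each strip into $2b$ square blocks. Put one fixed mark in each
of the remaining $L-h$ rows.

Let $\mathcal{X}$ be the set of inputs in which each of the first $h$ rows has exactly one
mark, this mark lies in the leftmost column of a block, and no block has two marks. Let
$\mathcal{Y}$ be the set of inputs obtained by erasing one of these $h$ marks. Call
$(X,Y)$ a pair if $X\in\mathcal{X}$ and $Y=X\setminus\{w\}\in\mathcal{Y}$. The two inputs
of a pair have different answers. Each $X$ belongs to $h$ pairs. Each $Y$ belongs to $b+1$
pairs, one for each free block in the strip of its empty row. Thus the number of pairs is
$h|\mathcal{X}|=(b+1)|\mathcal{Y}|$. Let $\E$ be the uniform average over pairs.

To a pair we assign the weight $f(x)=(1-|x-w|/b)_+$, where the distance is taken in the
maximum norm in the square. Then $|\nabla_ef|\leq1/b$. Say that the pair is near $x$ if
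$|x-w|\leq b$. If it is not near $x$, then $f$ vanishes at $x$ and at all neighbors of $x$.
Only a bounded number of blocks lie within distance $b$ of a given $x$. Once $X$ or $Y$ is
given, each block contains at most one possible $w$. Hence every input belongs to at most
$C$ pairs near $x$. By the Cauchy--Schwarz inequality, for any unit vectors $\xi^X$ and
$\zeta^Y$,
\begin{equation}
\E\sum_{x:\,|x-w|\leq b}\ \sum_{y=x\text{ or }y\sim x}\|\xi^X(x)\|\,\|\zeta^Y(y)\|
\leq\frac{C\sqrt{|\mathcal{X}||\mathcal{Y}|}}{h|\mathcal{X}|}\leq\frac C{\sqrt{hb}} .
\label{cs}
\end{equation}

Put $p_t=\mathrm{Re}\,\E\langle\psi_t^X,(1-f)\psi_t^Y\rangle$. By (\ref{cs}), $p_t$ differs
from $\mathrm{Re}\,\E\langle\psi_t^X,\psi_t^Y\rangle$ by at most $C/\sqrt{hb}$. Hence
$p_0=1-o(1)$, and (\ref{fid}) gives $p_T\leq2\sqrt2/3+o(1)$ for a correct algorithm. By
Lemma \ref{lgreen},
\begin{equation*}
|p_t-p_{t-1}|\leq\E\,|\langle U_t\phi_t^X,[f,U_t]\phi_t^Y\rangle| .
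\end{equation*}
If $U_t$ is Z-local, the blocks $[f,U_t]_{xy}$ have norm at most $1/b$, and they vanish
unless $y\sim x$ and the pair is near $x$. So (\ref{cs}) gives
$|p_t-p_{t-1}|\leq C/(b\sqrt{hb})$. If $U_t$ is H-local, we use (\ref{duh}) and apply the
same argument to $[f,H]$ for each value of the integration variable. In all cases
$T\geq cb\sqrt{hb}\geq cL^{5/4}$. Since $L^{5/4}=N^{5/8}$, this proves Theorem \ref{trow}.

\begin{thebibliography}{99}

\bibitem{AA} S. Aaronson, A. Ambainis, Quantum search of spatial regions, Theory of
Computing 1 (2005), 47--79.

\bibitem{Am} A. Ambainis, Quantum lower bounds by quantum arguments, J. Comput. System
Sci. 64 (2002), 750--767.

\bibitem{ABNOR} A. Ambainis, A. Ba\v{c}kurs, N. Nahimovs, R. Ozols, A. Rivosh, Search by
quantum walks on two-dimensional grid without amplitude amplification, Proc. TQC 2012,
Lecture Notes in Comput. Sci. 7582, 87--97.

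\bibitem{AKR} A. Ambainis, J. Kempe, A. Rivosh, Coins make quantum walks faster, Proc. SODA
2005, 1099--1108.

\bibitem{AKV} A. Ambainis, M. Kokainis, J. Vihrovs, Improved algorithm and lower bound for
variable time quantum search, Proc. TQC 2023.

\bibitem{BM} P. Beame, W. Machmouchi, The quantum query complexity of AC$^0$, Quantum Inf.
Comput. 12 (2012), 670--676.

\bibitem{Be} A. Belovs, Quantum walks and electric networks, arXiv:1302.3143.

\bibitem{Ben} P. Benioff, Space searches with a quantum robot, Contemp. Math. 305 (2002),
1--12.

\bibitem{BBBV} C. Bennett, E. Bernstein, G. Brassard, U. Vazirani, Strengths and weaknesses
of quantum computing, SIAM J. Comput. 26 (1997), 1510--1523.

\bibitem{BBHT} M. Boyer, G. Brassard, P. H\o yer, A. Tapp, Tight bounds on quantum
searching, Fortschr. Phys. 46 (1998), 493--505.

\bibitem{CRRST} A. Chandra, P. Raghavan, W. Ruzzo, R. Smolensky, P. Tiwari, The electrical
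resistance of a graph captures its commute and cover times, Comput. Complexity 6 (1996),
312--340.

\bibitem{CG} A. Childs, J. Goldstone, Spatial search and the Dirac equation, Phys. Rev. A
70 (2004), 042312.

\bibitem{Gr} L. Grover, A fast quantum mechanical algorithm for database search, Proc. STOC
1996, 212--219.

\bibitem{IV} H. Islami, B. Vainberg, Large time behavior of the solutions to the difference
wave operators, arXiv preprint, March 2005.

\bibitem{MNRS} F. Magniez, A. Nayak, P. Richter, M. Santha, On the hitting times of quantum
versus random walks, Algorithmica 63 (2012), 91--116.

\bibitem{Sz} M. Szegedy, Quantum speed-up of Markov chain based algorithms, Proc. FOCS
2004, 32--41.

\bibitem{Tu} A. Tulsi, Faster quantum-walk algorithm for the two-dimensional spatial
search, Phys. Rev. A 78 (2008), 012310.

\bibitem{Za} C. Zalka, Grover's quantum searching algorithm is optimal, Phys. Rev. A 60
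(1999), 2746--2751.

\end{thebibliography}

\end{document}
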